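\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dt}{\partial_t}
\newcommand{\dzb}{\partial_{\bar z}}
\newcommand{\les}{\lesssim}
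\newcommand{\lel}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Weak universality for the two-dimensional NLS]
{Weak universality of global dynamics for the two-dimensional nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35R60, 37K60, 60H30}
\keywords{weak universality; nonlinear Schr\"odinger equation; discrete nonlinear Schr\"odinger equation; Gibbs measure}

\begin{abstract}
We prove weak universality for the invariant Gibbs dynamics of the defocusing Wick ordered nonlinear Schr\"odinger equation on the two-dimensional torus, constructed by Bourgain (1996) in the cubic case and by Deng, Nahmod, and Yue (2024) for higher powers. The microscopic model is either the nearest-neighbor lattice equation or a frequency truncated equation, and its potential is a general $C^5$ function which need not be a polynomial. We treat a weakly nonlinear regime and a low temperature regime. We first show that the Gibbs measures converge and place them on one probability space. We then prove that the dynamics converge globally in time. For this, we join each model to a model of fixed dimension by a path of Hamiltonian systems, and we use the invariance of all the Gibbs measures along the path to control the linearized flow.
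\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
We study the defocusing Wick ordered nonlinear Schr\"odinger equation (NLS) on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{NLS}
i\dt u+(\Delta-1)u=ra\,\wick{|u|^{2r-2}u},
\end{equation}
where $r\ge2$ is an integer and $a>0$. Its Gibbs measure is the complex $\Phi^{2r}_2$-measure, whose samples are distributions and not functions. Global dynamics preserving this measure were constructed by Bourgain \cite{Bo96} for $r=2$ and by Deng-Nahmod-Yue \cite{DNY} for all $r$. Our aim is to show that these dynamics describe the large-scale behavior of a wide class of microscopic Hamiltonian systems in thermal equilibrium.

A statement of this kind, in which only finitely many parameters of the microscopic nonlinearity survive in the limit, is called \emph{weak universality}. For parabolic stochastic PDEs it goes back to Hairer-Quastel \cite{HQ} for the KPZ equation and to Hairer-Xu \cite{HX} for the $\Phi^4_3$-model. Furlan-Gubinelli \cite{FG} treated non-polynomial nonlinearities in the weakly nonlinear regime. For wave equations, a local-in-time result was obtained by Gubinelli-Koch-Oh \cite{GKO}. Global-in-time results for fractional wave equations with polynomial nonlinearities are due to Sun-Tzvetkov-Xu \cite{STX}, Liu-Tzvetkov-Wang \cite{LTW}, and Liu \cite{Liu}. The closing remarks of the introduction of \cite{Liu} name two open directions: dispersive equations other than wave equations, Schr\"odinger equations in particular, and global-in-time results for non-polynomial nonlinearities.

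For Schr\"odinger equations, continuum limits of lattice models are known for data with finite energy \cite{KLS,HY,HKNY} and, for the integrable Ablowitz-Ladik chain, for data in $L^2$ \cite{KOVW}. These results do not reach the support of the two-dimensional Gibbs measure, where the mass is infinite and the equation has to be renormalized. In a different direction, Nam-Zhu-Zhu \cite{NZZ} recently derived time correlations of renormalized Hartree equations from bosonic Gibbs states. We are not aware of an earlier weak universality result for \eqref{NLS}.

In this paper, we prove global-in-time weak universality for \eqref{NLS} for every $r\ge2$. We allow non-polynomial potentials, and we allow lattice models as well as frequency truncated ones. Our starting point is the strategy of \cite{Liu}, which builds on \cite{STX,LTW} and on Bourgain-Bulut \cite{BB}. There, the Gibbs measures of the macroscopic models are realized on one probability space, their invariance supplies the $L^\infty$-bounds that a dispersive flow cannot provide, and these bounds are inserted in a stability estimate. Two new difficulties appear for \eqref{NLS}. First, the Duhamel operator gains no derivative, and for a general nonlinearity the solution is not a Gaussian term plus a smoother remainder. Second, in the weakly nonlinear regime, the terms that should disappear carry only negative powers of $\log N$, whereas they carry negative powers of $N$ in \cite{STX,LTW,Liu}. We deal with both by applying the invariance argument to a whole path of models; see Subsection~\ref{SUB:dyn}.

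\subsection{The microscopic and macroscopic models}\label{SUB:models}
Let $V\in C^5(\C;\R)$ be a function of $|z|$ whose derivatives of order at most five grow at most polynomially. Given $N\in\N$, set $h=\frac{2\pi}{2N+1}$. Our main microscopic model is the discrete NLS
\begin{equation}\label{micro}
i\dt\Psi(j)+\sum_{|j'-j|=1}\big(\Psi(j')-\Psi(j)\big)=\epsilon_N(\dzb V)(\Psi(j)),
\qquad j\in(\Z/(2N+1)\Z)^2 .
\end{equation}
We also consider its analogue on the torus $(\R/(2N+1)\Z)^2$, with the usual Laplacian and a frequency cutoff of order one, which is the type of model used in \cite{STX,Liu}. After rescaling space by $h$, the two settings are described by a group $G_N$, a set of frequencies $\Lambda_N$, and a dispersion relation $\omega_N(n)=1+\nu(n_1)+\nu(n_2)$:
\begin{align*}
\text{lattice:}&\quad G_N=h\Z^2/2\pi\Z^2, && \Lambda_N=\{-N,\dots,N\}^2, && \nu(k)=2h^{-2}(1-\cos hk);\\
\text{continuum:}&\quad G_N=\T^2, && \Lambda_N=\{n\in\Z^2:\jb n\le N\}, && \nu(k)=k^2 .
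\end{align*}
Here $\jb n=(1+|n|^2)^{1/2}$. All our results hold in both settings.

We equip $G_N$ with its Haar probability measure. Let $E_N\subset L^2(G_N)$ be the span of the functions $e_n(x)=e^{in\cdot x}$, $n\in\Lambda_N$. We also regard its elements as trigonometric polynomials on $\T^2$. Let $\pi_N$ be the orthogonal projection onto $E_N$, which is the identity on the lattice, and let $H_N$ be the Fourier multiplier with symbol $\omega_N$. The macroscopic model is
\begin{equation}\label{macro}
i\dt u_N=H_Nu_N+\pi_N\big[(\dzb\cV_N)(u_N)\big],\qquad u_N(t)\in E_N,
\end{equation}
with a potential $\cV_N$ given below. It conserves the $L^2$-norm, so its solutions are global.

Let $g=(g_n)_{n\in\Z^2}$ be independent standard complex Gaussian random variables, with $\E|g_n|^2=1$ and joint law $\PP$. We set
\begin{equation}\label{data}
\phi_N=\sum_{n\in\Lambda_N}\frac{g_n}{\omega_N(n)^{1/2}}e_n,\qquad
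\phi=\sum_{n\in\Z^2}\frac{g_n}{\jb n}e_n,\qquad
\sigma_N=\E|\phi_N(x)|^2\sim\log N .
\end{equation}
For a function $f$ on $\C$ and $\sigma\ge0$, let
\[
Q_\sigma f(z)=\E f(z+\sqrt\sigma g_0).
\]
This is the heat semigroup generated by $\cL=\partial_z\dzb$. The Wick ordering of a polynomial $P$ is $\wick{P}_\sigma=e^{-\sigma\cL}P$. Following \cite{HX,STX}, we call $\jb V=Q_1V$ the averaged potential. We consider two regimes.

\medskip\noindent
\textbf{(W) The weakly nonlinear regime.} We assume that, for some $r\ge2$ and $a>0$,
\begin{gather}
\jb V(z)=\jb V(0)+a|z|^{2r}+o(|z|^{2r})\quad\text{as }z\to0,\label{W1}\\
\jb V(z)>\jb V(0)\quad\text{for }z\ne0,\qquad \liminf_{|z|\to\infty}V(z)>\jb V(0).\label{W2}
\end{gather}
We take $\epsilon_N=h^2\sigma_N^{r-1}$ and $u_N(t,x)=\sigma_N^{1/2}e^{-it}\Psi(h^{-2}t,h^{-1}x)$. This gives \eqref{macro} with
\begin{equation}\label{VW}
\cV_N(z)=\sigma_N^r\big(V(\sigma_N^{-1/2}z)-\jb V(0)\big).
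\end{equation}
In this regime $\Psi$ is of order one, so the dynamics sees the whole function $V$. The potential may even be bounded. For instance, $V(z)=1-3e^{-|z|^2/2}+3e^{-2|z|^2}$ has $\jb V(z)=(1-e^{-|z|^2/3})^2$, and so it satisfies the assumptions with $r=2$ and $a=\frac19$.

\medskip\noindent
\textbf{(T) The low temperature regime.} Here $r=2$. We assume that, for some $a,c>0$,
\begin{equation}\label{T1}
V(z)=a|z|^4+O(|z|^5)\quad\text{as }z\to0,\qquad V(z)\ge c\min(|z|^4,|z|^2)\quad\text{for all }z .
\end{equation}
We take $\epsilon_N=1$ and $u_N(t,x)=h^{-1}e^{i(4a\sigma_N-1)t}\Psi(h^{-2}t,h^{-1}x)$. This gives \eqref{macro} with
\begin{equation}\label{VT}
\cV_N(z)=h^{-4}V(hz)-4a\sigma_N|z|^2+2a\sigma_N^2 .
\end{equation}
Now the equation \eqref{micro} is fixed, and the Gibbs measure below corresponds to a temperature of order $N^{-2}$. Examples are the cubic lattice NLS, $V(z)=a|z|^4$, and the saturable one, $V(z)=|z|^2-\log(1+|z|^2)$.

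\medskip
In both regimes we put $P(z)=a|z|^{2r}$. Throughout the paper, $N$ is larger than a constant depending on $V$.

\subsection{Gibbs measure for the macroscopic model}
Let $\mu_N=\Law(\phi_N)$. The Gibbs measure of \eqref{macro} is
\[
d\varrho_N=\mathcal Z_N^{-1}e^{-\cR_N(u)}d\mu_N(u),\qquad \cR_N(u)=\int_{G_N}\cV_N(u)\,dx .
\]
To describe the limit, let $\Pi_L$ be the projection onto the frequencies $\jb n\le L$, and set
\[
\sigma_L^\dagger=\sum_{\jb n\le L}\jb n^{-2},\qquad
R_L^\dagger=\int_{\T^2}\wick{P}_{\sigma_L^\dagger}(\Pi_L\phi)\,dx .
\]
It is classical that $R_L^\dagger$ converges in every $L^p(\PP)$, $p<\infty$, to a limit $R$, and that $e^{-R}$ has finite moments of all orders; see \cite{Nel,OT}. The $\Phi^{2r}_2$-measure $\rho$ is the law of $\phi$ under $Z^{-1}e^{-R}\PP$, where $Z=\E e^{-R}$.

\begin{theorem}\label{THM:meas}
In each of the regimes \textup{(W)} and \textup{(T)}, we have $e^{-\cR_N(\phi_N)}\to e^{-R}$ in $L^p(\PP)$ for every $1\le p<\infty$. In particular, $\varrho_N$ converges weakly to $\rho$ on $H^{-s}(\T^2)$ for every $s>0$.
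\end{theorem}

As for wave equations \cite{STX,Liu}, the positivity of the averaged potential is close to being necessary for this statement.

\begin{proposition}\label{PROP:nec}
Let $r\ge2$ and let $\cV_N$ be given by \eqref{VW}. If $\jb V(y)<\jb V(0)$ for some $y\in\C$, then there is $c>0$ such that $\log\mathcal Z_N\ge c\sigma_N^r$ for all large $N$.
\end{proposition}

\subsection{Representation of the Gibbs measure initial data}
On the lattice, $\omega_N(n)/\jb n^2$ stays away from $1$ on a positive fraction of the frequencies, so the field $\phi_N$ does not resemble a truncation of $\phi$ at high frequencies. We therefore couple the Gibbs measures through the coefficients $g$. We write $\phi_N[g]$ and $\phi[g]$ for the series in \eqref{data}.

\begin{corollary}\label{COR:rep}
In each of the regimes \textup{(W)} and \textup{(T)}, there are random sequences $g^{(N)}$ and $g^{(\infty)}$ on one probability space $(\Sigma,\mathcal G,\mathbb Q)$, with laws absolutely continuous with respect to $\PP$, such that
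\[
\Law(\phi_N[g^{(N)}])=\varrho_N,\qquad \Law(\phi[g^{(\infty)}])=\rho,\qquad
\lim_{N\to\infty}\mathbb Q\big(g^{(N)}\ne g^{(\infty)}\big)=0 .
\]
\end{corollary}

\subsection{Dynamical convergence}\label{SUB:dyn}
The solution of \eqref{NLS} is defined through the Galerkin approximations
\begin{equation}\label{Gal}
i\dt u_L^\dagger=(1-\Delta)u_L^\dagger+\Pi_L\big[(\dzb\wick{P}_{\sigma_L^\dagger})(u_L^\dagger)\big],\qquad u_L^\dagger(0)=\Pi_L\phi .
\end{equation}
We give $C(\R_+;H^{-s}(\T^2))$ the topology of locally uniform convergence.

\begin{theorem}[\cite{Bo96,DNY}]\label{THM:known}
For every $s>0$, the solution $u_L^\dagger$ converges in $\PP$-probability in $C(\R_+;H^{-s}(\T^2))$ to a limit $u=u[g]$. Under $Z^{-1}e^{-R}\PP$, the law of $u(t)$ is $\rho$ for every $t\ge0$.
\end{theorem}

The constants are normalized differently in \cite{Bo96,DNY}, and more is proved there. We do not rely on these works, since our argument also gives Theorem~\ref{THM:known} in the form stated. Our main result is the following.

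\begin{theorem}\label{THM:dyn}
Consider the regime \textup{(W)} or \textup{(T)}, in the lattice or the continuum setting. Let $s>0$, and let $u_N[g]$ be the solution of \eqref{macro} with initial data $\phi_N[g]$.

\smallskip\noindent
\textup{(i) (Gaussian data)} As $N\to\infty$, $u_N[g]$ converges to $u[g]$ in $\PP$-probability in $C(\R_+;H^{-s}(\T^2))$.

\smallskip\noindent
\textup{(ii) (Gibbs data)} The stationary solution $u_N[g^{(N)}]$ of \eqref{macro}, whose law at each time is $\varrho_N$, converges in $\mathbb Q$-probability in the same space to the stationary solution $u[g^{(\infty)}]$ of \eqref{NLS}.
\end{theorem}

Let us describe the proof. For each dyadic $L$, we replace $\cR_N$ by its conditional expectation given the frequencies $\jb n\le L$. This defines an effective model with solution $u_{N,L}$. For fixed $L$, its nonlinear part is a system of ordinary differential equations that converges to \eqref{Gal} as $N\to\infty$. It is therefore enough to show that $u_{N,2M}-u_{N,M}$ is bounded by a negative power of $M$, uniformly in $N$. In this way the logarithmically small terms are never treated as a perturbation.

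We join the models at the levels $M$ and $2M$ by a path of Hamiltonians and differentiate the solution $u^\theta$ along the path. The derivative solves the linearized equation, with a forcing term of size about $M^{-s}$ in $H^{-s}$. We thus need the linearized flow to grow by at most $M^{o(1)}$. The $L^\infty$-bounds given by invariance only yield the growth $\exp((\log M)^C)$. To improve on this, we split the linearized operator into dyadic pieces and average the piece at scale $L$ over time intervals of length $L^{-9/10}$. On such an interval the solution is close to a linear wave, so the smallness of the average is a property of the state at the start of the interval. Every model on the path has an invariant Gibbs measure, and hence this property needs to be checked only for a Gaussian field. The average is small except for an operator of rank at most two, which we remove by using the conservation of mass and a gauge transform.

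Several ingredients come from earlier work. Comparing approximate solutions through invariance and a Gronwall argument with a subpolynomial loss is an idea of Bourgain-Bulut \cite{BB}. Random operator bounds, and the use of the mass and of a gauge transform to remove resonances, are central in \cite{Bo96,DNY}. The noncommutative Khintchine inequality was used to prove such bounds in \cite{Bri,Kan}. Frequency-dependent time intervals go back to \cite{BGT}, and Young integration was applied to NLS in \cite{CG}. Gaussian calculus was used for non-polynomial nonlinearities in \cite{FG}.

\begin{remark}
The proofs use only three properties of $\cV_N$, listed in Definition~\ref{DEF:adm}. They therefore apply to other scalings, and to any limiting potential $P$ that is a polynomial in $|z|^2$ with a positive leading coefficient.
\end{remark}

\begin{remark}
Our lattice has an odd number of sites on each side. For an even number, there is a frequency $k$ for which $\omega_N(n+k)+\omega_N(n)$ does not depend on $n$, and Lemma~\ref{LEM:count} fails at this frequency. We do not treat that case.
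\end{remark}

\section{Notations and preliminary lemmas}

\subsection{Notations}
We write $A\les B$ if $A\le CB$. Constants may change from line to line and never depend on $N$. The letters $L$ and $M$ denote dyadic numbers in $\{1,2,4,\dots\}$, and we set
\[
\ell_L=1+\log L,\qquad \tau_L=L^{-9/10},\qquad \delta=\tfrac1{40}.
\]
In both settings, $\frac4{\pi^2}\jb n^2\le\omega_N(n)\le\jb n^2$ on $\Lambda_N$. On the lattice, we view $\omega_N$ as a function on the dual group $\widehat G_N=(\Z/(2N+1)\Z)^2$. In the continuum, $\widehat G_N=\Z^2$.

From now on we often drop $N$ from the notation. We put $\Lambda^L=\{n\in\Lambda_N:\jb n\le L\}$ and let $E^L$ be the span of $e_n$, $n\in\Lambda^L$. The symbol $\Pi_L$ now stands for the orthogonal projection of $L^2(G_N)$ onto $E^L$. Note that $E^L=E_N$ for $L\ge2N$. We also set
\[
U(t)=e^{-itH_N},\qquad \varsigma_L=\sum_{n\in\Lambda^L}\omega_N(n)^{-1},
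\]
so that $1\le\varsigma_L\les\ell_L$. For $w\in E_N$, we let $\|w\|_{H^s}^2=\sum\jb n^{2s}|\widehat w(n)|^2$, and $\|w\|_{L^\infty}$ is the supremum over $\T^2$. Spatial integrals are over $G_N$ unless stated otherwise. We regard $L^2(G_N)$ as a real Hilbert space with the pairing
\[
(w,w')=2\Real\int w\overline{w'}\,dx .
\]
Operators are real-linear, and $D$ denotes the real Fr\'echet derivative. The propagator $U(t)$ preserves this pairing and all $H^s$-norms.

\subsection{Tools from stochastic analysis}
We use the following two inequalities. The first is due to Maurey and Pisier \cite[Theorem 2.2]{Pis}.

\begin{lemma}\label{LEM:Pis}
Let $\gamma,\gamma'$ be independent standard Gaussian vectors in $\R^d$. Let $\Phi$ be a $C^1$ map from $\R^d$ to a finite-dimensional normed space $B$, whose derivative grows at most polynomially. Then, for $1\le p<\infty$,
\[
\big(\E\|\Phi(\gamma)-\E\Phi(\gamma)\|_B^p\big)^{1/p}\le\frac\pi2\big(\E\|D\Phi(\gamma)[\gamma']\|_B^p\big)^{1/p}.
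\]
\end{lemma}

The second is a form of the noncommutative Khintchine inequality \cite{LP}; see also \cite[Section 3]{vH}.

\begin{lemma}\label{LEM:NCK}
Let $T=\sum_j\gamma_jT_j$ be a finite sum, where the $\gamma_j$ are independent standard real Gaussian variables and the $T_j$ are real symmetric $d\times d$ matrices. Then, for $2\le p<\infty$,
\[
\big(\E\|T\|_{\mathrm{op}}^p\big)^{1/p}\les\sqrt p\,d^{1/p}\sup_{|w|=1}\big(\E|Tw|^2\big)^{1/2}.
\]
\end{lemma}

We also need a bound on the linear evolution of the Gaussian data.

\begin{lemma}\label{LEM:sup}
For $2\le p<\infty$, we have
\[
\Big\|\sup_{0\le t\le1}\|U(t)\Pi_L\phi_N\|_{L^\infty}\Big\|_{L^p(\PP)}\les\ell_L^{1/2}(p+\ell_L)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $f=U(t)\Pi_L\phi_N$ and $p_1=p+\ell_L+1\ge4$. Apply the embedding $W^{1,4}\subset L^\infty$ on boxes of size $L^{-2}\times L^{-1}\times L^{-1}$, followed by H\"older's inequality. This gives
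\[
\sup|f|\les L^{4/p_1}\big\||f|+L^{-1}|\nabla f|+L^{-2}|\dt f|\big\|_{L^{p_1}([0,1]\times\T^2)} .
\]
At each point, $f$, $L^{-1}\nabla f$, and $L^{-2}\dt f$ are Gaussian with variance $\les\ell_L$. Since $L^{4/p_1}\les1$, it remains to take the $L^{p_1}(\PP)$-norm.
\end{proof}

Finally, if $\eta=(\Pi_{2L}-\Pi_L)\phi_N$ and $f\in L^2(G_N)$ is deterministic, then $(\eta,f)$ is a centered Gaussian variable. By Bessel's inequality,
\begin{equation}\label{pair}
\|(\eta,f)\|_{L^p(\PP)}\les\sqrt p\,L^{-1}\|f\|_{L^2}.
\end{equation}

\subsection{Deterministic tools}
The next lemma is a version of the large sieve inequality.

\begin{lemma}\label{LEM:sieve}
Let $(\xi_j)$ be a finite family of real numbers such that every interval of length $\tau^{-1}$ contains $\xi_j$ for at most $\mathfrak n$ indices $j$. Then
\[
\sum_j\Big|\int_0^\tau f(t)e^{it\xi_j}dt\Big|^2\les\mathfrak n\,\tau\int_0^\tau|f(t)|^2dt .
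\]
\end{lemma}

\begin{proof}
Let $\Phi(\xi)=\int_0^\tau f(t)e^{it\xi}dt$. On an interval $J$ of length $\tau^{-1}$, we have $\sup_J|\Phi|^2\les\tau\int_J|\Phi|^2+\tau^{-1}\int_J|\Phi'|^2$. Sum over a partition of $\R$ and use Plancherel's theorem.
\end{proof}

The following substitute for Gronwall's inequality takes oscillation in time into account.

\begin{lemma}\label{LEM:Young}
Let $B$ be a finite-dimensional normed space and let $T,K\ge1$. Let $A(t)$, $0\le t\le T$, be a continuous family of operators on $B$ such that $\|\int_IA(t)dt\|\le K|I|^{3/4}$ for all intervals $I\subset[0,T]$ with $|I|\le1$. If $y'=Ay+f$ and $y(0)=0$, then
\[
\sup_{0\le t\le T}\|y(t)\|\le\exp(CK^{4/3}T)\int_0^T\|f(t)\|dt
\]
for an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $Y'=AY$ and $Y(t_0)=\mathrm{Id}$. Let $[Y]$ be the $\frac34$-H\"older seminorm of $Y$ on $[t_0,t_0+\tau]\cap[0,T]$, where $\tau\le1$. Young's inequality for Stieltjes integrals \cite{You} gives, for $t_1<t_2$ in this interval,
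\[
\Big\|\int_{t_1}^{t_2}A(t)(Y(t)-Y(t_1))dt\Big\|\les K[Y](t_2-t_1)^{3/2}.
\]
Since $\|Y(t_1)\|\le1+[Y]\tau^{3/4}$, we get $[Y]\le K+CK\tau^{3/4}[Y]$. If $\tau=cK^{-4/3}$ with $c$ small, then $[Y]\le2K$, and so $\|Y\|\le2$ on the interval. Iterate this bound and use Duhamel's formula.
\end{proof}

\section{Counting and dispersive estimates}

This section contains the two facts about oscillation that we need from the dispersion relation.

\begin{lemma}\label{LEM:count}
Let $J\subset\R$ be an interval of length $\tau_L^{-1}$ and let $k\in\widehat G_N$. Then
\[
\#\{n\in\Lambda^{2L}:\omega_N(n+k)\pm\omega_N(n)\in J\}\les L^{2-2\delta},
\]
provided that $k\ne0$ in the case of the minus sign.
\end{lemma}

\begin{proof}
We fix one coordinate of $n$, for which there are $O(L)$ choices, and count the other. For the minus sign, we count a coordinate in which $k$ is nonzero. It is then enough to show that, for an integer $k$, the condition $\nu(n+k)\pm\nu(n)\in J$ holds for $O(L^{19/20})$ integers $|n|\le\min(2L,N)$. In the continuum, the two functions are $2(n+\frac k2)^2+\frac{k^2}2$ and $2kn+k^2$, and the claim is clear.

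On the lattice we take $|k|\le N$. We have
\begin{align*}
\nu(n+k)-\nu(n)&=4h^{-2}\sin(\tfrac{hk}2)\sin\big(h(n+\tfrac k2)\big),\\
\nu(n+k)+\nu(n)&=4h^{-2}-4h^{-2}\cos(\tfrac{hk}2)\cos\big(h(n+\tfrac k2)\big).
\end{align*}
Up to a constant, each function has the form $B\cos(hn+\vartheta)$. Hence the number of solutions is
\begin{equation}\label{cosc}
\les1+h^{-1}\big(L^{9/10}/|B|\big)^{1/2}.
\end{equation}
We always have $|B|\gtrsim h^{-1}$. For the minus sign this holds because $k\ne0$, and for the plus sign because $|\frac{hk}2|\le\frac\pi2-\frac h4$. Thus \eqref{cosc} is enough when $L>N/8$. It is also enough when $|B|\gtrsim h^{-2}$, which is the case if $|k|\ge N/4$ for the minus sign and if $|k|\le3N/4$ for the plus sign.

In the remaining cases, $|n|\le N/4$. For the minus sign we then have $|h(n+\frac k2)|\le\frac{3\pi}8$, and for the plus sign $\frac\pi{12}\le|h(n+\frac k2)|\le\frac{3\pi}4$. So the derivative of the function in $n$ has modulus $\gtrsim|B|h\gtrsim1$, and there are $O(L^{9/10})$ solutions.
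\end{proof}

\begin{lemma}\label{LEM:disp}
For $f\in E^{2L}$, we have
\[
\int_0^{\tau_L}\|U(t)f\|_{L^\infty}dt\les L^{-2\delta}\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\tau=\tau_L$ and $\mathcal K(t,x)=\sum_{n\in\Lambda^{2L}}e^{i(n\cdot x-t\omega_N(n))}$. We recall van der Corput's estimate \cite[Theorem 2.2]{GK}: if $\psi$ is real and $\lambda\le|\psi''|\le\alpha\lambda$ on an interval of length at most $X$, where $X\ge1$, then the sum of $e^{i\psi}$ over the integers in the interval is $O(\alpha X\lambda^{1/2}+\lambda^{-1/2})$.

Fix $n_2$. Then $n_1$ runs over an interval of length $O(L)$. In the continuum, and on the lattice if $L\le N/8$, we have $|\nu''|\sim1$ on this interval. Otherwise, we set $\kappa=\tau^{1/3}$ and discard the $O(\kappa L)$ integers with $|\cos hn_1|<\kappa$. This leaves at most three intervals, on which $2\kappa\le|\nu''|\le2$. In all cases,
\[
\|\mathcal K(t)\|_{L^\infty}\les L\big(\kappa L+\kappa^{-1/2}L|t|^{1/2}+\kappa^{-1/2}|t|^{-1/2}\big).
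\]
As $\tau\ge L^{-1}$, we obtain $\int_{-\tau}^\tau\|\mathcal K(t)\|_{L^\infty}dt\les L^2\tau^{4/3}$. The $TT^*$ argument then gives
\[
\|U(t)f\|_{L^2([0,\tau];L^\infty)}\les L\tau^{2/3}\|f\|_{L^2}.
\]
We conclude by the Cauchy-Schwarz inequality, since $L\tau^{7/6}=L^{-1/20}$.
\end{proof}

\section{Convergence of the Gibbs measures}

\subsection{Effective potentials}
We define the effective potential and the effective energy at scale $L$ by
\[
V_L=V_{N,L}=Q_{\sigma_N-\varsigma_L}\cV_N,\qquad R_L(u)=R_{N,L}(u)=\int V_L(\Pi_Lu)\,dx .
\]
Then $R_L(\phi_N)$ is the conditional expectation of $\cR_N(\phi_N)$ given $\Pi_L\phi_N$, and $R_L=\cR_N$ for $L\ge2N$.

\begin{definition}\label{DEF:adm}
Let $P$ be a real polynomial in $|z|^2$ with a positive leading coefficient. A sequence of radial functions $\cV_N\in C^5(\C;\R)$, whose derivatives of order at most five grow at most polynomially, is \emph{admissible with limit $P$} if there are $C,q\ge1$ such that
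\begin{enumerate}
\item[(A1)] $|D^kV_{N,L}(z)|\le C(\ell_L+|z|)^q$ for all $N$, $L$, $z$, and $0\le k\le5$;
\item[(A2)] $V_{N,L}(z)\ge-C\ell_L^q$ for all $N$, $L$, and $z$;
\item[(A3)] $Q_{\sigma_N}\cV_N\to P$ pointwise as $N\to\infty$.
\end{enumerate}
\end{definition}

The sequence $\cV_N=\wick{P}_{\sigma_N}$ is admissible, since in this case $V_{N,L}=\wick{P}_{\varsigma_L}$. With this choice, the continuum model \eqref{macro} is the Galerkin equation \eqref{Gal}.

\begin{lemma}\label{LEM:adm}
In the regimes \textup{(W)} and \textup{(T)}, the sequence $\cV_N$ is admissible with limit $a|z|^{2r}$.
\end{lemma}

\begin{proof}
We write $\sigma=\sigma_N$.

\smallskip\noindent
\textbf{Case 1:} the regime (W). We may assume that $\jb V(0)=0$. Let $W_\kappa=Q_{1-\kappa}V$ for $0\le\kappa\le1$. Then
\begin{equation}\label{scal}
V_{N,L}(z)=\sigma^rW_{\varsigma_L/\sigma}(\sigma^{-1/2}z),\qquad Q_\sigma\cV_N(z)=\sigma^r\jb V(\sigma^{-1/2}z),
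\end{equation}
and (A3) follows from \eqref{W1}.

For $\kappa\le\frac12$, the function $W_\kappa(y)$ is smooth in $(\kappa,y)$ and satisfies $\partial_\kappa W=-\cL W$. By \eqref{W1}, the derivatives $\partial_\kappa^jD^kW$ vanish at $(0,0)$ when $2j+k<2r$. Taylor's formula gives
\begin{equation}\label{Tay}
W_\kappa(y)=a\,\wick{|y|^{2r}}_\kappa+O\big((\sqrt\kappa+|y|)^{2r+1}\big)\qquad\text{for }\kappa\le\tfrac12,\ |y|\le1 .
\end{equation}
In the same region, it also gives
\[
|D^kW_\kappa(y)|\les(\sqrt\kappa+|y|)^{\max(2r-k,0)}\jb y^{C},\qquad 0\le k\le5 .
\]
Outside this region, the last bound follows from the growth assumption on $V$. Inserting it in \eqref{scal}, we obtain (A1).

For (A2), it suffices to show that $W_\kappa(y)\ge-C\kappa^r$. We have $\wick{|y|^{2r}}_\kappa\ge\frac12|y|^{2r}-C\kappa^r$. So \eqref{Tay} gives the bound when $\sqrt\kappa\le\varepsilon$ and $|y|\le\varepsilon$, for some small $\varepsilon>0$. By the second condition in \eqref{W2}, $V$ is bounded below, and there is $y_0$ such that $W_\kappa(y)>0$ for all $|y|\ge y_0$ and all $\kappa\in[0,1]$. By the first condition in \eqref{W2} and compactness, there is $0<\kappa_0\le\varepsilon^2$ such that $W_\kappa(y)>0$ for $\varepsilon\le|y|\le y_0$ and $\kappa\le\kappa_0$. Finally, for $\kappa\ge\kappa_0$ we have $W_\kappa\ge\inf V\ge-C\kappa^r$.

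\smallskip\noindent
\textbf{Case 2:} the regime (T). Let $Y(z)=h^{-4}V(hz)-a|z|^4$, so that $\cV_N=a\,\wick{|z|^4}_\sigma+Y$. By \eqref{T1} and Taylor's formula, there is $q\ge1$ such that $|D^kY(z)|\les h\jb z^q$ for $k\le5$. Since $\sigma\sim\log N$, it follows that
\[
|D^kQ_{\sigma'}Y(z)|\les h^{1/2}\jb z^q\qquad\text{for }0\le\sigma'\le\sigma,\ k\le5 .
\]
As $V_{N,L}=a\,\wick{|z|^4}_{\varsigma_L}+Q_{\sigma-\varsigma_L}Y$, we obtain (A1) and (A3), and also (A2) for $|z|\le h^{-1/(2q)}$. For larger $z$, we use the lower bound in \eqref{T1} and the fact that $|z+\sqrt{\sigma'}g_0|\ge|z|$ with probability at least $\frac12$. For $N$ large, this gives
\[
V_{N,L}(z)\ge\tfrac c2|z|^2\min(|z|^2,h^{-2})-4a\sigma(|z|^2+\sigma)\ge0 .\qedhere
\]
\end{proof}

In the rest of the paper, apart from Subsection~\ref{SUB:nec}, $\cV_N$ is any admissible sequence with limit $P$.

\begin{lemma}\label{LEM:fixedL}
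For fixed $L$, we have $V_{N,L}\to\wick{P}_{\sigma_L^\dagger}$ in $C^2_{\mathrm{loc}}(\C)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By (A1), the sequence is precompact in $C^2_{\mathrm{loc}}$, and every limit point $W$ grows at most polynomially. We have $Q_{\varsigma_L}V_{N,L}=Q_{\sigma_N}\cV_N$ and $\varsigma_L\to\sigma_L^\dagger$. Hence $Q_{\sigma_L^\dagger}W=P$, by (A3) and dominated convergence. The heat semigroup is injective on tempered distributions, so $W=\wick{P}_{\sigma_L^\dagger}$.
\end{proof}

\begin{lemma}\label{LEM:inc}
Let $\mathcal D=\partial_z^j\dzb^k$ with $j+k\le4$, and let $\psi$ be a function on $G_N$ with $|\psi|\le1$. Then, for $2\le p<\infty$,
\[
\Big\|\int\psi\,\big[(\mathcal DV_{2L})(\Pi_{2L}\phi_N)-(\mathcal DV_L)(\Pi_L\phi_N)\big]dx\Big\|_{L^p(\PP)}\les(p\ell_L)^CL^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\eta=(\Pi_{2L}-\Pi_L)\phi_N$, and let $\E_\eta$ be the expectation in $\eta$ alone. For each $x$, the variable $\eta(x)$ has the law of $(\varsigma_{2L}-\varsigma_L)^{1/2}g_0$. Therefore
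\begin{equation}\label{mart}
\E_\eta(\mathcal DV_{2L})(z+\eta(x))=(\mathcal DV_L)(z),\qquad z\in\C,
\end{equation}
and the integral is centered under $\E_\eta$. Its derivative in the direction of an independent copy $\eta'$ is $\int(f_1\eta'+f_2\overline{\eta'})dx$, where $|f_1|+|f_2|\les(\ell_L+\|\Pi_{2L}\phi_N\|_{L^\infty})^q$ by (A1). We conclude by Lemma~\ref{LEM:Pis}, \eqref{pair}, and Lemma~\ref{LEM:sup}.
\end{proof}

\subsection{Convergence and representation of the Gibbs measures}

\begin{proof}[Proof of Theorem~\ref{THM:meas}]
We use Nelson's argument \cite{Nel}. Summing the bound in Lemma~\ref{LEM:inc} over dyadic scales, we get
\begin{equation}\label{Rdiff}
\|\cR_N(\phi_N)-R_L(\phi_N)\|_{L^p(\PP)}\les p^CL^{-1/2}.
\end{equation}
Hence $\PP(|\cR_N(\phi_N)-R_L(\phi_N)|>1)\les\exp(-cL^c)$ for some $c>0$. By (A2), $R_L\ge-C\ell_L^q$. Given a large $\lambda$, choose the largest $L$ with $C\ell_L^q+1\le\lambda$. We find that
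\[
\PP\big(\cR_N(\phi_N)<-\lambda\big)\les\exp\big(-c\exp(c\lambda^{1/q})\big).
\]
So $e^{-\cR_N(\phi_N)}$ is bounded in each $L^p(\PP)$. By the conditional Jensen inequality, we have in fact
\begin{equation}\label{expb}
\sup_{N,L}\big\|e^{-R_{N,L}(\phi_N)}\big\|_{L^p(\PP)}<\infty,\qquad 1\le p<\infty .
\end{equation}
For fixed $L$, Lemma~\ref{LEM:fixedL} shows that $R_{N,L}(\phi_N)\to R_L^\dagger$ for every $g$. Together with \eqref{Rdiff}, this gives $\cR_N(\phi_N)\to R$ in probability. By \eqref{expb}, the exponentials converge in every $L^p(\PP)$. The weak convergence of $\varrho_N$ follows, since $\phi_N\to\phi$ in $H^{-s}$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:rep}]
We use the maximal coupling. Let $f_N=\mathcal Z_N^{-1}e^{-\cR_N(\phi_N)}$ and $f=Z^{-1}e^{-R}$, and sample $g^{(\infty)}$ from $f\PP$. For each $N$, set $g^{(N)}=g^{(\infty)}$ with conditional probability $\min(1,f_N/f)(g^{(\infty)})$. Otherwise, sample $g^{(N)}$ from the probability measure proportional to $(f_N-f)_+\PP$. Then $g^{(N)}$ has law $f_N\PP$, and $\mathbb Q(g^{(N)}\ne g^{(\infty)})\le\frac12\|f_N-f\|_{L^1(\PP)}\to0$.
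\end{proof}

\subsection{Necessity of the positivity condition}\label{SUB:nec}

\begin{proof}[Proof of Proposition~\ref{PROP:nec}]
We translate $g_0$ by $\sqrt{\sigma_N}\,y$ and apply Jensen's inequality:
\begin{align*}
\log\mathcal Z_N
&=\log\E\exp\big(-\cR_N(\phi_N+\sqrt{\sigma_N}\,y)-\sigma_N|y|^2-2\sqrt{\sigma_N}\Real(\bar yg_0)\big)\\
&\ge\sigma_N^r\big(\jb V(0)-\jb V(y)\big)-\sigma_N|y|^2 .
\end{align*}
The claim follows, since $r\ge2$ and $\sigma_N\to\infty$.
\end{proof}

\section{Dynamical weak universality}

\subsection{On the effective dynamics}
The gradient of $R_L$ for the pairing $(\cdot,\cdot)$ is
\[
F_L(u)=\Pi_L\big[(\dzb V_L)(\Pi_Lu)\big].
\]
Let $u_{N,L}$ be the solution in $E_N$ of
\[
i\dt u=H_Nu+F_L(u),\qquad u(0)=\phi_N .
\]
Its modes outside $\Lambda^L$ evolve linearly, and $u_{N,L}=u_N$ for $L\ge2N$. The goal of this section is the following uniform approximation result.

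\begin{proposition}\label{PROP:unif}
For all $s,T,\varepsilon>0$, we have
\[
\lim_{L\to\infty}\ \sup_N\ \PP\Big(\sup_{0\le t\le T}\|u_N(t)-u_{N,L}(t)\|_{H^{-s}}>\varepsilon\Big)=0 .
\]
\end{proposition}

We fix a large dyadic number $M$ and compare $u_{N,M}$ with $u_{N,2M}$. These two solutions agree outside $\Lambda^{2M}$, so we work in the space $E^{2M}$. We write $\mu$ for the law of $\Pi_{2M}\phi_N$.

For $L\le2M$ and $u\in E^{2M}$, we define a function $b_L$ on $G_N$ and two real numbers $c_L$, $d_L$ by
\[
b_L(u)=(\dzb\cL V_L)(\Pi_Lu),\quad
c_L(u)=\int(\cL V_L)(\Pi_Lu)\,dx,\quad
d_L(u)=\int(\cL^2V_L)(\Pi_Lu)\,dx .
\]
We also set
\[
A_L(u)w=(\cL V_L)(\Pi_Lu)\,w+(\dzb^2V_L)(\Pi_Lu)\,\overline w .
\]
Then
\begin{equation}\label{DF}
DF_L(u)[w]=\Pi_LA_L\Pi_Lw,\qquad Dc_L(u)[w]=(b_L,\Pi_Lw).
\end{equation}
The operator $A_L$ contains resonant interactions that do not become small after averaging in time. We subtract them, and define a symmetric operator on $E^{2M}$ by
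\begin{equation}\label{defS}
S_L(u)w=\Pi_{2M}\Big[A_Lw-(\Pi_Lu,w)\,b_L-(b_L,w)\,\Pi_Lu+d_L\,(\Pi_Lu,w)\,\Pi_Lu\Big].
\end{equation}
We write $\|\cdot\|_{(s)}$ for the operator norm on $E^{2M}$ equipped with the $H^{-s}$-norm. By interpolation,
\begin{equation}\label{interp}
\|\cdot\|_{(s)}\le\|\cdot\|_{(0)}^{1-s}\,\|\cdot\|_{(1)}^s,\qquad 0\le s\le1 .
\end{equation}

\begin{lemma}\label{LEM:S}
Let $L\le2M$, $0\le s\le1$, and $u,u'\in E^{2M}$. Then
\begin{align}
\|S_L(u)\|_{(s)}&\les L^s\big(\ell_L+\|\Pi_Lu\|_{L^\infty}\big)^C,\label{S1}\\
\|S_L(u)-S_L(u')\|_{(0)}&\les\big(\ell_L+\|\Pi_Lu\|_{L^\infty}+\|\Pi_Lu'\|_{L^\infty}\big)^C\|\Pi_L(u-u')\|_{L^\infty}.\label{S2}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{S2} and the case $s=0$ of \eqref{S1} follow directly from (A1). Let $X=\ell_L+\|\Pi_Lu\|_{L^\infty}$. By Bernstein's inequality and (A1), the functions $\Pi_Lu$ and $b_L$, as well as the coefficients of $A_L$, have Lipschitz norm $\les LX^C$ in $x$. The product rule then bounds $S_L(u)$ on $H^1$ by $CLX^C$. On the lattice we use the product rule for difference quotients, which define an equivalent $H^1$-norm because $\omega_N(n)\sim\jb n^2$. Since $S_L(u)$ is symmetric, duality gives the case $s=1$, and \eqref{interp} gives the rest.
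\end{proof}

\subsection{Regularity of the stochastic terms}
For $L\le M$, we consider the time average
\[
\cT_L(u)=\int_0^{\tau_L}U(-t)\,(S_{2L}-S_L)(U(t)u)\,U(t)\,dt .
\]
The following lemma is our main probabilistic estimate.

\begin{lemma}\label{LEM:op}
For $L\le M$ and $p\ge2\ell_M$, we have
\[
\big\|\,\|\cT_L(u)\|_{(0)}\big\|_{L^p(\mu)}\les p^C\tau_LL^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $\tau=\tau_L$ and $\eta=(\Pi_{2L}-\Pi_L)\phi_N$. In this proof we write $u=u(t)=U(t)\Pi_{2L}\phi_N$ and
\[
X=\ell_L+\sup_{0\le t\le1}\|u(t)\|_{L^\infty}.
\]
By Lemma~\ref{LEM:sup}, any fixed power of $X$ has $L^p(\PP)$-norm $\les p^C$. For $w,w'\in E^{2M}$, the definition \eqref{defS} reads
\begin{equation}\label{form}
(S_{2L}(u)w,w')=\int D^2V_{2L}(u)[w,w']\,dx-(u,w)(b,w')-(b,w)(u,w')+d\,(u,w)(u,w'),
\end{equation}
where $b=b_{2L}(u)$ and $d=d_{2L}(u)$. We set
\[
\cT^+=\int_0^\tau U(-t)S_{2L}(u(t))U(t)\,dt,
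\]
so that
\begin{equation}\label{split}
\cT_L=\int_0^\tau U(-t)\big(\E_\eta S_{2L}(u)-S_L(u)\big)U(t)\,dt+\big(\cT^+-\E_\eta\cT^+\big).
\end{equation}

\smallskip\noindent
\textbf{Step 1:} the first term in \eqref{split}. Fix $t$, and note that $U(t)\eta$ has the same law as $\eta$. Substitute $u=\Pi_Lu+U(t)\eta$ in the pairings $(u,w)$ and $(u,w')$ in \eqref{form}. By \eqref{mart}, the terms without a pairing against $U(t)\eta$ have $\E_\eta$-expectation equal to $(S_L(u)w,w')$. Each of the other terms has the form $(U(t)\eta,w)\,O(X^C\|w'\|_{L^2})$, or this form with $w$ and $w'$ exchanged. By the Cauchy-Schwarz inequality and \eqref{pair},
\[
\|\E_\eta S_{2L}(u)-S_L(u)\|_{(0)}\les L^{-1}(\E_\eta X^{C})^{1/2}.
\]
The contribution of this term is therefore $\les p^C\tau L^{-1}$.

\smallskip\noindent
\textbf{Step 2:} reduction of the second term. Let $\eta'$ be an independent copy of $\eta$, with expectation $\E'$, and let $T$ be the derivative of $\cT^+$ with respect to $\eta$ in the direction $\eta'$. By Lemma~\ref{LEM:Pis}, it is enough to estimate $\|T\|_{(0)}$. Given $\phi_N$, the operator $T$ is a Gaussian series of symmetric operators on a space of dimension $O(M^2)$, and $M^{2/p}\les1$. By Lemma~\ref{LEM:NCK}, it is thus enough to prove that
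\begin{equation}\label{goal}
\E'\|Tw_0\|_{L^2}^2\les X^C\tau^2L^{-2\delta}\qquad\text{whenever }w_0\in E^{2M},\ \|w_0\|_{L^2}=1 .
\end{equation}

Let $y=U(t)\eta'$ and $w=U(t)w_0$. For any real-valued $C^2$ function $f$ on $\C$, we have
\[
D^2f[y,w']=2\Real\big(\cL f\,y\overline{w'}+\partial_z^2f\,yw'\big).
\]
We differentiate \eqref{form} in the direction $y$. We apply the last identity with $f=DV_{2L}[w]$ to the first term, and with $f=\cL V_{2L}$ to the term $(Db[y],w')=\int D^2(\cL V_{2L})(u)[y,w']dx$. The result is
\begin{equation}\label{Tw}
Tw_0=\int_0^\tau U(-t)\Pi_{2M}\big[a_1y+\overline{a_2y}+\zeta_1(y)\,b+\zeta_2(y)\,u\big]dt,
\end{equation}
where
\begin{align*}
a_1&=D(\cL V_{2L})(u)[w]-(u,w)\,(\cL^2V_{2L})(u)-(b,w)+d\,(u,w),\\
a_2&=D(\partial_z^2V_{2L})(u)[w]-(u,w)\,(\partial_z^2\cL V_{2L})(u),\\
\zeta_1(y)&=-(y,w),\\
\zeta_2(y)&=-(Db[y],w)+d\,(y,w)+Dd[y]\,(u,w).
\end{align*}
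By (A1), we have $\|a_1(t)\|_{L^2}+\|a_2(t)\|_{L^2}\les X^C$, and $\zeta_1,\zeta_2$ are real-linear functionals on $L^2$ of norm $\les X^C$. Moreover, $\int D(\cL V_{2L})(u)[w]dx=(b,w)$ and $\int(\cL^2V_{2L})(u)dx=d$. Therefore
\begin{equation}\label{mean0}
\int a_1(t,x)\,dx=0\qquad\text{for every }t .
\end{equation}
The corrections in \eqref{defS} were chosen to produce this cancellation.

\smallskip\noindent
\textbf{Step 3:} proof of \eqref{goal}. By Minkowski's inequality and \eqref{pair}, the terms with $\zeta_1$ and $\zeta_2$ in \eqref{Tw} contribute $\les X^C\tau^2L^{-2}$. Since the Fourier coefficients of $\eta'$ are independent, the term with $a_1$ contributes at most
\[
\sum_{n\in\Lambda^{2L}\setminus\Lambda^L}\frac1{\omega_N(n)}\sum_{k\in\widehat G_N}\Big|\int_0^\tau\widehat{a_1}(t,k)\,e^{it(\omega_N(n+k)-\omega_N(n))}dt\Big|^2 .
\]
The term $k=0$ vanishes by \eqref{mean0}. For $k\ne0$, we use $\omega_N(n)\gtrsim L^2$ and sum in $n$ by Lemma~\ref{LEM:sieve} and Lemma~\ref{LEM:count}. We obtain the bound
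\[
CL^{-2}\cdot L^{2-2\delta}\,\tau\int_0^\tau\|a_1(t)\|_{L^2}^2dt\les X^C\tau^2L^{-2\delta}.
\]
Since $\omega_N$ is even, the term with $a_2$ contributes at most
\[
\sum_{n\in\Lambda^{2L}\setminus\Lambda^L}\frac1{\omega_N(n)}\sum_{k\in\widehat G_N}\Big|\int_0^\tau\widehat{a_2}(t,k)\,e^{-it(\omega_N(n+k)+\omega_N(n))}dt\Big|^2 .
\]
This is estimated in the same way, now using the plus sign in Lemma~\ref{LEM:count}, for which every $k$ is allowed.
\end{proof}

We now collect all the stochastic terms in one quantity. For $u\in E^{2M}$, we write from now on
\[
\eta=u-\Pi_Mu,\qquad m(u)=\|\eta\|_{L^2}^2-(\varsigma_{2M}-\varsigma_M),
\]
and we define
\begin{equation}\label{defN}
\begin{split}
\cN_M(u)={}&\max_{L\le2M}\sup_{0\le t\le1}\|U(t)\Pi_Lu\|_{L^\infty}
+M|m(u)|+M\|F_{2M}(u)-F_M(u)\|_{H^{-1}}\\
&+\max_{L\le M}\Big(L|c_{2L}(u)-c_L(u)|+L|d_{2L}(u)-d_L(u)|+\tau_L^{-1}L^\delta\|\cT_L(u)\|_{(0)}\Big).
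\end{split}
\end{equation}

\begin{proposition}\label{PROP:N}
There is a constant $C_0\ge1$ such that, for all large $M$, the function $\cN_M$ is $M^{C_0}$-Lipschitz for the $L^2$-norm on the ball $\{\|u\|_{L^2}\le M\}$, and
\[
\mu\big(\cN_M(u)>(\log M)^{C_0}\big)\le e^{-(\log M)^2}.
\]
\end{proposition}

\begin{proof}
The Lipschitz bound follows from (A1), \eqref{S2}, and the inequality $\|u\|_{L^\infty}\les M\|u\|_{L^2}$ on $E^{2M}$.

We claim that $\|\cN_M\|_{L^p(\mu)}\les p^C$ for $p\ge2\ell_M$. There are $O(\ell_M)$ quantities in \eqref{defN}, so we may bound each one separately. For the $L^\infty$-norms we use Lemma~\ref{LEM:sup}, for $c_L$ and $d_L$ we use Lemma~\ref{LEM:inc}, and for $\cT_L$ we use Lemma~\ref{LEM:op}. The variable $m$ is centered and $Dm[\eta']=(\eta,\eta')$, so it is handled by Lemma~\ref{LEM:Pis} and \eqref{pair}. Finally,
\[
F_{2M}(u)-F_M(u)=\Pi_{2M}\big[(\dzb V_{2M})(u)-(\dzb V_M)(\Pi_Mu)\big]+(\Pi_{2M}-\Pi_M)\big[(\dzb V_M)(\Pi_Mu)\big].
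\]
For the first term, we apply Lemma~\ref{LEM:inc} to each Fourier coefficient and use $\sum_{\jb n\le2M}\jb n^{-2}\les\ell_M$. The second term has $H^{-1}$-norm $\les M^{-1}(\ell_M+\|\Pi_Mu\|_{L^\infty})^q$. This proves the claim. The tail bound follows from Chebyshev's inequality with $p=(\log M)^2$.
\end{proof}

\subsection{A path of models and its linearization}\label{SUB:path}
Fix a smooth function $\chi:\R\to[-2,2]$ with bounded derivative such that $\chi(x)=x$ for $|x|\le1$. We define energies $R^\theta$ and real-valued functions $c^\theta$ on $E^{2M}$, for $0\le\theta\le2$, as follows. For $0\le\theta\le1$, let
\[
R^\theta=R_M+\theta\chi(mc_M),\qquad c^\theta=c_M+\theta\,md_M .
\]
For $\theta=1+\beta$ with $0\le\beta\le1$, let
\[
R^\theta=(1-\beta)R^1+\beta R_{2M},\qquad c^\theta=(1-\beta)c^1+\beta c_{2M}.
\]
Thus $R^0=R_M$ and $R^2=R_{2M}$. The purpose of the first half of the path is that $R^1$ responds to a change of $\|\eta\|_{L^2}^2$ in the same way as $R_{2M}$, to leading order.

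Let $F^\theta$ be the gradient of $R^\theta$, and let $u^\theta$ solve
\begin{equation}\label{path}
i\dt u^\theta=H_Nu^\theta+F^\theta(u^\theta),\qquad u^\theta(0)=\Pi_{2M}\phi_N .
\end{equation}
Then $u^0=\Pi_{2M}u_{N,M}$ and $u^2=\Pi_{2M}u_{N,2M}$. The functions $R^\theta$, $c^\theta$, $c_L$, and $d_L$ are invariant under $u\mapsto e^{i\alpha}u$. Hence \eqref{path} conserves $\|u\|_{L^2}$ and has global solutions. For $\theta\le1$, the energy $R^\theta$ is also invariant under rotating $\eta$ alone, so $\|\eta\|_{L^2}$ and $\|\Pi_Mu\|_{L^2}$ are conserved separately. By Liouville's theorem, the flow of \eqref{path} preserves the measure $e^{-R^\theta}\mu$.

The solution $u^\theta$ is continuous in $\theta$, and it is $C^1$ in $\theta$ on each of $[0,1]$ and $[1,2]$. At $\theta=1$, the statements below apply to each one-sided derivative. We introduce the gauge transform
\[
\Gamma^\theta(t)=\int_0^tc^\theta(u^\theta(t'))\,dt',\qquad v^\theta=e^{i\Gamma^\theta}u^\theta,
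\]
and we set
\begin{equation}\label{defw}
w^\theta=\begin{cases}
e^{-i\Gamma^\theta}\partial_\theta\Pi_Mv^\theta,&0\le\theta\le1,\\
e^{-i\Gamma^\theta}\partial_\theta v^\theta,&1\le\theta\le2 .
\end{cases}
\end{equation}

\begin{lemma}\label{LEM:lin}
Fix $\theta$ and write $u=u^\theta$, $w=w^\theta$. Suppose that $|m(u)c_M(u)|<1$ on $[0,T]$. Then
\begin{equation}\label{lineq}
i\dt w=H_Nw+\cS w+f,\qquad w(0)=0,
\end{equation}
on $[0,T]$, where $\cS$ and $f$ are given as follows, with all functions evaluated at $u(t)$. If $0\le\theta\le1$, then
\begin{align*}
\cS w&=\Pi_MS_M\Pi_Mw+\theta m\big(\Pi_MDb_M[w]-Dd_M[w]\,\Pi_Mu\big),\\
f&=m\big(\Pi_Mb_M-d_M\Pi_Mu\big).
\end{align*}
If $\theta=1+\beta$ with $0\le\beta\le1$, then
\begin{align*}
\cS w&=\beta S_{2M}w+(1-\beta)\Big[\Pi_MS_M\Pi_Mw+c_M(w-\Pi_Mw)-d_M\,(\eta,w)\,\eta\\
&\hspace{4.2cm}+m\big(\Pi_MDb_M[w]-Dd_M[w]\,u\big)\Big],\\
f&=F_{2M}-F_M-c_M\eta-m\Pi_Mb_M-(c_{2M}-c_M-md_M)\,u .
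\end{align*}
\end{lemma}

\begin{proof}
In a neighborhood of the trajectory we may omit $\chi$. There, the gradient of $\chi(mc_M)$ is $c_M\eta+m\Pi_Mb_M$.

We first take $\theta=1+\beta$, so that $w=\partial_\theta u+i(\partial_\theta\Gamma)u$. By phase invariance, $iu$ solves the linearization of \eqref{path}, and $Dc^\theta[iu]=0$. In particular,
\begin{equation}\label{dGam}
\dt\partial_\theta\Gamma=Dc^\theta[w]+(\partial_\theta c^\theta)(u).
\end{equation}
Differentiating \eqref{path} in $\theta$, we therefore get
\[
i\dt w=H_Nw+\big(DF^\theta[w]-Dc^\theta[w]\,u\big)+\big((\partial_\theta F^\theta)(u)-(\partial_\theta c^\theta)(u)\,u\big).
\]
The last bracket is $f$. The conserved quantity $\|u^\theta(t)\|_{L^2}^2$ does not depend on $\theta$, and $(u,iu)=0$. Hence $(u,w)=0$. By \eqref{DF} and \eqref{defS}, this gives
\[
DF_{2M}[w]-Dc_{2M}[w]\,u=S_{2M}w .
\]
Next, since $Dm[w]=(\eta,w)$, we have
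\begin{align*}
DF^1[w]&=\Pi_MA_M\Pi_Mw+(b_M,\Pi_Mw)\,\eta+c_M(w-\Pi_Mw)+(\eta,w)\,\Pi_Mb_M+m\Pi_MDb_M[w],\\
Dc^1[w]&=(b_M,\Pi_Mw)+d_M\,(\eta,w)+m\,Dd_M[w].
\end{align*}
We insert $u=\Pi_Mu+\eta$ and $(\eta,w)=-(\Pi_Mu,w)$. Then $DF^1[w]-Dc^1[w]\,u$ is the expression in square brackets in the statement.

Now take $0\le\theta\le1$. The number $m=m(u^\theta(t))$ depends neither on $t$ nor on $\theta$, and \eqref{path} decouples:
\begin{equation}\label{decouple}
\begin{split}
i\dt\Pi_Mu&=H_N\Pi_Mu+F_M(u)+\theta m\,\Pi_Mb_M(u),\\
\eta(t)&=\exp\Big(-i\theta\int_0^tc_M(u)\,dt'\Big)U(t)\eta(0).
\end{split}
\end{equation}
The first equation is closed and phase invariant. We apply the previous computation to it, treating $m$ as a constant and using $(\Pi_Mu,w)=0$. This gives \eqref{dGam} and the stated formulas.
\end{proof}

\subsection{Stability estimate}
With $C_0$ as in Proposition~\ref{PROP:N}, we set
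\[
\lambda_1=(\log M)^{C_0},\qquad \lambda_2=(\log\log M)^2 .
\]
Given $A\ge1$, we let $L_0$ be the dyadic number with $(\log M)^A\le L_0<2(\log M)^A$.

\begin{proposition}\label{PROP:stab}
There are $A\ge1$ and $s_0>0$ such that the following holds for all $0<s\le s_0$, $T\ge1$, and $M\ge M_0(s,T)$. Let $\theta\in[0,2]$, and suppose that
\begin{equation}\label{boot}
\sup_{0\le t\le T}\cN_M(u^\theta(t))\le4\lambda_1,\qquad
\sup_{0\le t\le T}\|\Pi_{L_0}u^\theta(t)\|_{L^\infty}\le4\lambda_2 .
\end{equation}
Then
\begin{equation}\label{stab}
\sup_{0\le t\le T}\|w^\theta(t)\|_{H^{-s}}\le M^{-s/2},\qquad
\sup_{0\le t\le T}\|\partial_\theta u^\theta(t)\|_{L^2}\le M .
\end{equation}
\end{proposition}

\begin{proof}
We write $u=u^\theta$ and $w=w^\theta$. The notation $X\lel Y$ means that $X\le C(\log M)^CY$, with $C$ independent of $N$, $M$, $L$, $\theta$, $s$, $T$, and $A$. By the first bound in \eqref{boot} and (A1), all derivatives of $V_L$ of order at most five, evaluated at $\Pi_Lu(t)$, are $\lel1$ for $L\le2M$. Also, $|m|\lel M^{-1}$. Thus Lemma~\ref{LEM:lin} applies for large $M$, and
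\begin{equation}\label{Fb}
\|F^\theta(u(t))\|_{L^2}\lel1 .
\end{equation}
We assume that $s\le\delta/4$. Below, $I\subset[0,T]$ is an interval with $|I|\le1$.

\smallskip\noindent
\textbf{Step 1:} high scales. Let $L\le M$, and set
\[
B_L(t)=U(-t)\,(S_{2L}-S_L)(u(t))\,U(t).
\]
Consider an interval $J=[t_0,t_0+\tau_L]\subset[0,T]$. By Duhamel's formula, Lemma~\ref{LEM:disp}, and \eqref{Fb}, we have
\[
\int_J\big\|\Pi_{L'}\big(u(t)-U(t-t_0)u(t_0)\big)\big\|_{L^\infty}dt\lel\tau_LL^{-2\delta},\qquad L'\in\{L,2L\}.
\]
Both $\Pi_{L'}u(t)$ and $\Pi_{L'}U(t-t_0)u(t_0)$ are bounded in $L^\infty$ by $4\lambda_1$. So \eqref{S2} gives
\[
\Big\|\int_JB_L\,dt-U(-t_0)\cT_L(u(t_0))U(t_0)\Big\|_{(0)}\lel\tau_LL^{-2\delta}.
\]
By the bound on $\cN_M(u(t_0))$, we conclude that $\|\int_JB_L\,dt\|_{(0)}\lel\tau_LL^{-\delta}$. By \eqref{S1}, we also have $\|\int_JB_L\,dt\|_{(1)}\lel\tau_LL$. Hence, by \eqref{interp},
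\[
\Big\|\int_JB_L\,dt\Big\|_{(s)}\lel\tau_LL^{-\delta(1-s)+s}\le\tau_LL^{-\delta/2}.
\]
We divide $I$ into intervals of length $\tau_L$ and one shorter interval, on which we use \eqref{S1}. This gives
\[
\Big\|\int_IB_L\,dt\Big\|_{(s)}\lel|I|L^{-\delta/2}+\min(|I|,\tau_L)L^s\les|I|^{3/4}L^{-\delta/2}.
\]
The power of $\log M$ in this estimate does not depend on $A$ or $s$. We can therefore fix $A\ge C_0$ so large that
\begin{equation}\label{high}
\sum_{L_0\le L\le M}\Big\|\int_IB_L\,dt\Big\|_{(s)}\le|I|^{3/4}
\end{equation}
for large $M$. We then set $s_0=\min(\frac\delta4,\frac1{4A})$.

\smallskip\noindent
\textbf{Step 2:} low scales and the remaining terms. We have $\ell_{L_0}\les\log\log M$ and $L_0^s\les(\log M)^{1/4}$. By \eqref{S1} and the second bound in \eqref{boot},
\[
\|S_{L_0}(u(t))\|_{(s)}\les(\log M)^{1/4}(\log\log M)^C .
\]
By \eqref{boot} and (A1), we also have
\[
|c_M|+|d_M|\le|c_{L_0}|+|d_{L_0}|+\sum_{L\ge L_0}\frac{4\lambda_1}L\les(\log\log M)^C .
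\]
The frequencies of $\eta$ satisfy $M<\jb n\le2M$. Hence the operator $w\mapsto(\eta,w)\eta$ has $\|\cdot\|_{(s)}$-norm
\[
\les\|\eta\|_{L^2}^2=m+\varsigma_{2M}-\varsigma_M\les1 .
\]
The terms in $\cS$ that carry a factor $m$ have $\|\cdot\|_{(0)}$-norm $\lel M^{-1}$, and therefore $\|\cdot\|_{(s)}$-norm $\lel M^{s-1}$.

We write each of $S_M$ and $S_{2M}$ as the sum of $S_{L_0}$ and of the increments $S_{2L}-S_L$ with $L\ge L_0$. Since $\Pi_M$ commutes with $U(t)$, the bounds above and \eqref{high} give, for large $M$,
\begin{equation}\label{YS}
\Big\|\int_IU(-t)\,\cS\,U(t)\,dt\Big\|_{(s)}\le(\log M)^{1/2}|I|^{3/4}.
\end{equation}

\smallskip\noindent
\textbf{Step 3:} conclusion. By \eqref{defN} and \eqref{boot}, the forcing term in Lemma~\ref{LEM:lin} satisfies $\|f\|_{L^2}\lel1$ and $\|f\|_{H^{-1}}\lel M^{-1}$. So $\|f\|_{H^{-s}}\lel M^{-s}$. We apply Lemma~\ref{LEM:Young} to $U(-t)w(t)$, using \eqref{lineq} and \eqref{YS}. For $M\ge M_0(s,T)$, we get
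\[
\sup_{0\le t\le T}\|w(t)\|_{H^{-s}}\le CT(\log M)^C\exp\big(CT(\log M)^{2/3}\big)M^{-s}\le M^{-s/2}.
\]
It follows that $\|w\|_{L^2}\les M^{s/2}$, and then $|\partial_\theta\Gamma|\lel TM^{s/2}$ by \eqref{dGam}. In view of \eqref{defw}, we obtain the $L^2$-bound $\lel TM^{s/2}$ for $\partial_\theta u$ if $\theta\ge1$, and for $\partial_\theta\Pi_Mu$ if $\theta\le1$. In the latter case, the same bound for $\partial_\theta\eta$ follows from \eqref{decouple}. This proves the second estimate in \eqref{stab}.
\end{proof}

\subsection{A priori bounds with large probability}
We now use the invariance of the measures $e^{-R^\theta}\mu$. For $K\ge1$, let
\[
\Omega_K=\Big\{\sup_L|R_L(\phi_N)|\le K\Big\}.
\]
By Lemma~\ref{LEM:inc} and (A1), the expectation of $|R_1(\phi_N)|+\sum_L|R_{2L}(\phi_N)-R_L(\phi_N)|$ is bounded. Hence
\begin{equation}\label{OmK}
\PP(\Omega_K^c)\les K^{-1}.
\end{equation}

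\begin{lemma}\label{LEM:apriori}
There is an integer $B\ge C_0+1$ such that the following holds for all $K,T\ge1$ and $M\ge M_0(K,T)$. There is an event $\mathcal A_M$ with $\PP(\Omega_K\setminus\mathcal A_M)\le(\log M)^{-2}$ on which
\begin{align}
&\sup_{0\le t\le T}\cN_M(u^\theta(t))\le2\lambda_1\qquad\text{for all }\theta\in[0,2]\cap M^{-B}\Z,\label{ap1}\\
&\sup_{0\le t\le T}\|\Pi_{L_0}u^0(t)\|_{L^\infty}\le2\lambda_2 .\label{ap2}
\end{align}
\end{lemma}

\begin{proof}
On $\Omega_K$ we have $R^\theta(u^\theta(0))\le K+2$ for every $\theta$. By \eqref{expb} and H\"older's inequality, $\|e^{-R^\theta}\|_{L^2(\mu)}\les1$. The invariance of $e^{-R^\theta}\mu$ therefore gives, for any Borel set $\mathcal B\subset E^{2M}$ and any $\theta$ and $t$,
\begin{equation}\label{transfer}
\PP\big(\Omega_K\cap\{u^\theta(t)\in\mathcal B\}\big)\le e^{K+2}\int_{\mathcal B}e^{-R^\theta}d\mu\les e^K\mu(\mathcal B)^{1/2}.
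\end{equation}

We apply this with $\mathcal B=\{\cN_M>\lambda_1\}$ at all points $(\theta,t)\in[0,2]\times[0,T]$ with coordinates in $M^{-B}\Z$. By Proposition~\ref{PROP:N}, we have $\cN_M(u^\theta(t))\le\lambda_1$ at all these points, outside a subset of $\Omega_K$ of probability
\[
\les e^KTM^{2B}e^{-(\log M)^2/2}.
\]
In particular, the conserved $L^2$-norm is at most $\lambda_1\le M$. By \eqref{path} and (A1), it follows that $\|\dt u^\theta\|_{L^2}\le M^C$. If $B$ is large enough, the Lipschitz bound in Proposition~\ref{PROP:N} now gives \eqref{ap1}.

Next, Lemma~\ref{LEM:sup} with $p=c(\log\log M)^3$, for a small $c>0$, gives
\[
\mu\big(\|\Pi_{L_0}u\|_{L^\infty}>\lambda_2\big)\le\exp\big(-c(\log\log M)^3\big).
\]
When \eqref{ap1} holds, \eqref{Fb} shows that
\[
\|\dt\Pi_{L_0}u^0\|_{L^\infty}\les L_0^3\|u^0\|_{L^2}+L_0\|F^0(u^0)\|_{L^2}\le(\log M)^{C_1}
\]
for some constant $C_1$. We apply \eqref{transfer} with $\theta=0$ on a grid of times with spacing $(\log M)^{-C_1}$. This gives \eqref{ap2} outside a further subset of $\Omega_K$ of probability
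\[
\les e^KT(\log M)^{C_1}\exp\big(-\tfrac c2(\log\log M)^3\big).
\]
Both probabilities are $o((\log M)^{-2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:dyn}}

\begin{proof}[Proof of Proposition~\ref{PROP:unif}]
We may assume that $s\le s_0$ and $T\ge1$. Fix $K\ge1$, and let $M$ be large depending only on $s$, $T$, and $K$. We show that, on the event $\mathcal A_M$,
\begin{equation}\label{step}
\sup_{0\le t\le T}\|u_{N,2M}(t)-u_{N,M}(t)\|_{H^{-s}}\le M^{-s/10}.
\end{equation}

\smallskip\noindent
\textbf{Step 1:} a continuity argument in $\theta$. By Lemma~\ref{LEM:apriori}, the bounds \eqref{boot} hold at $\theta=0$. Let $\Theta\in[0,2]$ be the largest number such that they hold on all of $[0,\Theta]$. Then \eqref{stab} holds on $[0,\Theta]$.

Given $\theta\le\Theta$, let $\theta'$ be the largest point of $M^{-B}\Z$ with $\theta'\le\theta$. The second estimate in \eqref{stab} gives $\|u^\theta(t)-u^{\theta'}(t)\|_{L^2}\le M^{1-B}$. By \eqref{ap1} and Proposition~\ref{PROP:N}, we get
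\[
\cN_M(u^\theta(t))\le2\lambda_1+1\le3\lambda_1 .
\]
The first estimate in \eqref{stab} and \eqref{defw} give
\[
\|\Pi_{L_0}(v^\theta(t)-v^0(t))\|_{L^\infty}\les L_0^{1+s}M^{-s/2}.
\]
The gauge transform does not change the $L^\infty$-norm. So $\|\Pi_{L_0}u^\theta(t)\|_{L^\infty}\le3\lambda_2$ by \eqref{ap2}. Both bounds in \eqref{boot} are thus strict at $\Theta$, and by continuity $\Theta=2$.

We now integrate \eqref{stab} in $\theta$. For $\theta\le1$ we also use $\|\eta\|_{H^{-s}}\le2\lambda_1M^{-s}$. The result is
\begin{equation}\label{vdiff}
\sup_{0\le t\le T}\|v^2(t)-v^0(t)\|_{H^{-s}}\le3M^{-s/2}.
\end{equation}

\smallskip\noindent
\textbf{Step 2:} removing the gauge. Choose a dyadic $L\sim M^{s/8}$. By \eqref{boot}, we have
\[
|c_{2M}(u^2)-c_L(u^2)|+|c_M(u^0)-c_L(u^0)|\lel L^{-1}.
\]
By phase invariance, (A1), and \eqref{vdiff}, we have
\[
|c_L(u^2)-c_L(u^0)|=|c_L(v^2)-c_L(v^0)|\lel\|\Pi_L(v^2-v^0)\|_{L^2}\les L^sM^{-s/2}.
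\]
Hence $|\Gamma^2(t)-\Gamma^0(t)|\lel TM^{-s/8}$. Together with \eqref{vdiff} and $\|u^0\|_{L^2}\lel1$, this proves \eqref{step}.

\smallskip\noindent
\textbf{Step 3:} summation. Recall that $u_{N,M}=u_N$ for $M\ge2N$. Let $L$ be so large that $\sum_{M\ge L}M^{-s/10}\le\varepsilon$ and that the previous steps apply to all $M\ge L$. By \eqref{step}, \eqref{OmK}, and Lemma~\ref{LEM:apriori},
\[
\PP\Big(\sup_{0\le t\le T}\|u_N(t)-u_{N,L}(t)\|_{H^{-s}}>\varepsilon\Big)
\le\frac CK+\sum_{\substack{M\ge L\\ \text{dyadic}}}\frac1{(\log M)^2}\les\frac1K+\frac1{\log L},
\]
uniformly in $N$. We let $L\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:dyn}]
Fix $s,T,\varepsilon>0$, and let $\|\cdot\|$ be the norm of $C([0,T];H^{-s}(\T^2))$. The modes of $u_{N,L}$ outside $\Lambda^L$ evolve linearly, so
\[
\E\|u_{N,L}-\Pi_Lu_{N,L}\|^2\les\sum_{\jb n>L}\jb n^{-2-2s}\les_sL^{-2s}.
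\]
Combining this with Proposition~\ref{PROP:unif}, we see that every admissible sequence satisfies
\begin{equation}\label{final}
\lim_{L\to\infty}\ \sup_N\ \PP\big(\|u_N-\Pi_Lu_{N,L}\|>\varepsilon\big)=0 .
\end{equation}

We first apply \eqref{final} in the continuum setting with $\cV_N=\wick{P}_{\sigma_N}$. In this case $u_N=u_N^\dagger$, and $\Pi_Lu_{N,L}=u_L^\dagger$ for $L\le N$. Thus $u_N^\dagger$ is a Cauchy sequence in probability. Its limit is the process $u$ of Theorem~\ref{THM:known}.

Now let $\cV_N$ be any admissible sequence with limit $P$, in either setting. By Lemma~\ref{LEM:adm}, this covers the regimes (W) and (T). Fix $L$. For $N\ge L$, the function $\Pi_Lu_{N,L}$ solves an ordinary differential equation on the span of $\{e_n:\jb n\le L\}$, which does not depend on $N$. As $N\to\infty$, we have $\omega_N(n)\to\jb n^2$, the Riemann sums over $G_N$ converge to integrals over $\T^2$, and $V_{N,L}$ converges by Lemma~\ref{LEM:fixedL}. Hence the initial data converge, and the vector fields converge locally uniformly to the smooth vector field of \eqref{Gal}. It follows that $\|\Pi_Lu_{N,L}-u_L^\dagger\|\to0$ for every $g$. In the inequality
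\[
\|u_N-u\|\le\|u_N-\Pi_Lu_{N,L}\|+\|\Pi_Lu_{N,L}-u_L^\dagger\|+\|u_L^\dagger-u\|,
\]
we let $N\to\infty$ and then $L\to\infty$. By \eqref{final}, this proves part (i).

The law of $g^{(\infty)}$ is absolutely continuous with respect to $\PP$. So part (i) gives $u_N[g^{(\infty)}]\to u[g^{(\infty)}]$ in $\mathbb Q$-probability. By Corollary~\ref{COR:rep}, we have $u_N[g^{(N)}]=u_N[g^{(\infty)}]$ with probability tending to one. This proves the convergence in part (ii). Finally, $\varrho_N$ is invariant under \eqref{macro} by Liouville's theorem, so $u_N[g^{(N)}]$ is stationary. Its limit is therefore stationary, with law $\rho$ at each time. This also gives the last assertion of Theorem~\ref{THM:known}.
\end{proof}

\end{document}
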